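# New families of abelian difference sets, with densities dense in [0,1]

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every prime power $Q$ we construct an abelian difference set with parameters
$$\bigl(Q^5(Q^2+2Q+2),\ Q^3(Q^3+Q^2-1),\ Q^3(Q^2-1)\bigr),$$
as the first member of an explicit infinite series. The parameters are new for all $Q\ge3$, the smallest being $(4131,945,216)$. We then prove an asymptotic existence theorem for a class of parameters that extends the McFarland, Spence, Davis–Jedwab and Chen parameters. It implies that the densities $k/v$ of abelian difference sets are dense in $[0,1]$.

## 1. Introduction

A $(v,k,\lambda)$ *difference set* is a $k$-subset $D$ of a group of order $v$ such that every nonidentity element is a difference of two elements of $D$ in exactly $\lambda$ ways. Its *order* is $n=k-\lambda$ and its *density* is $k/v$. All groups here are abelian. The basic problem is to determine which parameters occur.

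### Previous results

The classical difference sets with $\gcd(v,n)>1$ fall into five families [1, 7], which can be written in a common form. For positive integers $\alpha,\beta,s$ put
$$q=\alpha+\beta,\qquad r=\frac{s-1}{\beta}+\frac{s+1}{\alpha},$$
and let $\mathcal P(\alpha,\beta;s)$ denote the parameters
$$v=qsr,\qquad k=s(\beta r+1),\qquad \lambda=\frac{\beta s(s+1)}{\alpha},\qquad n=s^2 .$$
Up to complementation, the five families are as follows, with $Q$ a prime power.

| Family | $(\alpha,\beta)$ | $s$ |
|---|---|---|
| Menon–Hadamard [10] | $(1,1)$ | certain integers |
| McFarland [9] | $(1,Q-1)$ | $Q^d$ |
| Spence [11] | $(2,1)$ | $3^d$ |
| Davis–Jedwab [4] | $(3,1)$ | $2^{2d+1}$ |
| Chen [2] | $(Q+1,Q-1)$, certain $Q$ | $Q^{2d+1}$ |

No further infinite family of parameters appeared between 1997 and December 2026. Then [15] gave a new family, all of whose members are counterexamples to the multiplier conjecture. Further counterexamples are in [16]. Any such counterexample has a prime that divides $n$ but not $v$.

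To my knowledge, two questions remain open.

1. Suppose $n$ is a power of a prime dividing $v$, as in the last four rows of the table. Can any other parameters occur?
2. Which numbers are limits of densities of difference sets?

For $\mathcal P(\alpha,\beta;s)$ we have
$$\frac kv=\frac\beta q+\frac1{qr},\qquad qr\ge 2s. \tag{1}$$
So, as $v\to\infty$, the densities in the five families and their complements accumulate only in the countable closed set
$$\mathcal L=\{0,1\}\cup\Bigl\{\tfrac1m,\ 1-\tfrac1m,\ \tfrac12\pm\tfrac1{2m}: m\ge2\Bigr\}.$$
The same holds for the classical families with $\gcd(v,n)=1$ (Singer, cyclotomic and twin prime power).

### New results

We answer both questions. Write $E_m$ for the elementary abelian group of prime power order $m$.

**Theorem A.** Let $Q$ be a prime power, $d\ge0$ and $s=Q^{6d+3}$. There is a difference set with parameters $\mathcal P(Q^2-Q+1,\,Q-1;\,s)$ in $E_{Q^2s}\times K$, for every abelian group $K$ of order $r$.

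The case $d=0$ gives the parameters in the abstract. For $Q=3,4,5$ they are
$$(4131,945,216),\qquad(26624,5056,960),\qquad(115625,18625,3000).$$

**Theorem B.** Let $p\in\{2,3\}$, and let $\alpha,\beta\ge2$ be coprime integers whose sum $q$ is a power of $p$. For every sufficiently large power $s$ of $p$, a difference set with parameters $\mathcal P(\alpha,\beta;s)$ exists if and only if these parameters are integers, that is, if and only if
$$\alpha\mid s+1\quad\text{and}\quad \beta\mid s-1. \tag{2}$$
It then exists in $E_{qs}\times K$ for every abelian group $K$ of order $r$.

For example, (2) holds for $(\alpha,\beta)=(5,11)$ with $s=2^{20i+10}$, for $(29,3)$ with $s=2^{28i+14}$, and for $(17,10)$ with $s=3^{16i+8}$.

**Theorem C.** The densities of abelian difference sets are dense in $[0,1]$.

Section 8 checks that the parameters lie outside all the earlier families. This holds for every member of Theorem A with $Q\ge3$, and for all large $s$ in Theorem B when $|\alpha-\beta|\ge3$.

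### Method

Our construction resembles an idea of Fickus, Iverson, Jasper and King [5]. From a quadric they obtain vectors that form a tight frame only for their own span. They then move these vectors by a group so that the spans form a tight fusion frame. Thus they pass from difference sets to fusion frames.

We go in the opposite direction. We use sets whose centered translates form a tight frame for their span, the simplest being a ruled quadric with one line removed. We move the spans by linear maps until they decompose the whole space orthogonally, and obtain a difference set.

The final assembly (Lemma 1) is the covering extended building set construction of Davis and Jedwab [4], which generalizes [9]. Lemmas 7 and 8 adapt the cyclotomic and lifting methods of Wilson [13, 14]. Obtaining an exact tiling from two multiple covers is in the spirit of Gruslys, Leader and Tomon [6].

## 2. Tiles

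Let $V$ be a finite vector space over $\mathbb F_p$. Put $V^\times=V\setminus\{0\}$, and let $\widehat V\cong V$ be the group of additive characters of $V$. The *transform* of $B\subseteq\widehat V$ is
$$\widehat B(x)=\frac1{|V|}\sum_{\chi\in B}\chi(x)\qquad(x\in V).$$

**Definition.** A set $C\subseteq V^\times$ is a *$(q,\beta)$-tile* if there is a *block* $B\subseteq\widehat V$ with
$$\widehat B(0)=\beta/q,\qquad |\widehat B(x)|=1/q\ \ (x\in C),\qquad \widehat B(x)=0\ \ (x\in V^\times\setminus C).$$

In frame language, the translates of $1_B-\beta/q$ form a tight frame for the span of the frequencies in $C$. Parseval's identity gives $|C|=\beta(q-\beta)$.

Let $U\le V$ and $B\subseteq\widehat U$. The set of characters of $V$ whose restriction to $U$ lies in $B$ has transform $\widehat B$ on $U$ and $0$ off $U$. This has two consequences.

* **(F1)** The image of a $(q,\beta)$-tile under an injective linear map is a $(q,\beta)$-tile. In particular, so is the graph $\{(x,\phi(x)):x\in C\}$ of any linear map $\phi$ over a $(q,\beta)$-tile $C$.
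* **(F2)** For $\chi_0\in\widehat U$, the set $\{\chi\in\widehat V:\chi|_U=\chi_0\}$ has transform $\chi_0/|U|$ on $U$ and $0$ off $U$.

**Lemma 1.** Let $|V|=qs$ with $q=\alpha+\beta$. Suppose that $V^\times$ is partitioned into one $(q,\beta+1)$-tile and some $(q,\beta)$-tiles. Then $\widehat V\times K$ contains a difference set with parameters $\mathcal P(\alpha,\beta;s)$, for every abelian group $K$ of order $r$.

*Proof.* Since $qs-1=(r-1)\alpha\beta+(\alpha-1)(\beta+1)$, there are exactly $r$ tiles. Index their blocks as $B_g$ for $g\in K$, with $B_0$ belonging to the $(q,\beta+1)$-tile. Put
$$D=\bigcup_{g\in K}B_g\times\{g\}.$$
Then $|D|=s(\beta r+1)$.

The characters of $\widehat V\times K$ are the pairs $(x,\psi)\in V\times\widehat K$. The sum of $(x,\psi)$ over $D$ is $qs\sum_g\widehat B_g(x)\psi(g)$. If $x\ne0$, exactly one term is nonzero, and the sum has modulus $s$. If $x=0$ and $\psi\ne1$, the sum is $s\bigl(1+\beta\sum_g\psi(g)\bigr)=s$.

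A subset is a difference set of order $n$ exactly when all its nontrivial character sums have modulus $\sqrt n$ [12]. So $D$ is a difference set of order $s^2$. ∎

**Lemma 2.** Let $W$ and $F$ be $\mathbb F_p$-spaces. Suppose $F^\times$ is partitioned into tiles, each spanning a space of dimension at most $\dim W$. Then $(W\oplus F)\setminus W$ is partitioned into graphs of linear maps over these tiles.

*Proof.* Identify $W$ with a finite field. For each tile $C$, choose a linear map $\phi:F\to W$ that is injective on the span of $C$. The sets $\{(w\phi(x),x):x\in C\}$, for $w\in W$, partition $W\times C$. ∎

## 3. Proof of Theorem A

In this section, subspaces and spans are over $\mathbb F_Q$.

**Lemma 3.** Let $\Pi_1,\dots,\Pi_m$ be distinct 2-dimensional subspaces containing a 1-dimensional subspace $\ell$.

1. If $m=Q-1$, then $\bigcup_i\Pi_i\setminus\{0\}$ is a $(Q^2,Q-1)$-tile. We call it a *fan* with *vertex* $\ell$.
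2. If $m=Q$, then $\bigcup_i\Pi_i\setminus\ell$ is a $(Q^2,Q)$-tile.

*Proof.* Choose characters $\chi_i$ of $\Pi_i$ with distinct restrictions to $\ell$. The sets $\{\chi:\chi|_{\Pi_i}=\chi_i\}$ are then disjoint. Let $B$ be their union.

By (F2), $Q^2\widehat B$ equals $\chi_i$ on $\Pi_i\setminus\ell$, equals $\sum_i\chi_i$ on $\ell$, and vanishes elsewhere. At a nonzero vector of $\ell$, the $Q$ characters of $\ell$ sum to $0$. So any $Q-1$ of them have a sum of modulus $1$ there. ∎

The next partition comes from the pencil of quadrics $\det(x,y)=bz^2$.

**Lemma 4.** The nonzero vectors of $\mathbb F_Q^5$ can be partitioned into fans and one $(Q^2,Q)$-tile.

*Proof.* Write vectors as $(x,y,z)$ with $x,y\in\mathbb F_Q^2$ and $z\in\mathbb F_Q$. We partition the projective points. Let $a$ range over representatives of the $Q+1$ one-dimensional subspaces of $\mathbb F_Q^2$.

*Fans of the first kind.* For each $a$ and each $b\in\mathbb F_Q$, take the vertex $\langle(a,ba,0)\rangle$ together with the points $\langle(x,y,1)\rangle$ satisfying
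$$\det(x,y)=b,\qquad y-bx=\mu a\ \text{ for some }\mu\ne0 .$$
For fixed $\mu$, these conditions say that $\det(x,\mu a)=b$ and $y=bx+\mu a$. They define an affine line with direction $(a,ba,0)$. The $Q-1$ values of $\mu$ therefore give a fan.

Given $(x,y,1)$, put $b=\det(x,y)$. If $y=bx$, then $b=0$ and so $y=0$. Conversely, $y=0$ gives $y-bx=0$. Hence these fans cover each point $\langle(x,y,1)\rangle$ with $y\ne0$ exactly once, and cover none with $y=0$.

*Fans of the second kind.* For each $a$, take the vertex $\langle(0,a,0)\rangle$ together with the points $\langle(a,y,0)\rangle$ satisfying $\det(a,y)\ne0$. Each nonzero value of the determinant gives a projective line through the vertex, so this is a fan. These fans cover each point with $z=0$ and $\det(x,y)\ne0$ exactly once.

The vertices of the two kinds are exactly the points with $z=0$ and $\det(x,y)=0$, each occurring once.

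What remains is $\{(x,0,z):z\ne0\}$. This is an affine plane, hence a union of $Q$ parallel affine lines. It is a $(Q^2,Q)$-tile by Lemma 3(2). ∎

**Lemma 5.** The set $\mathbb F_{Q^6}^\times$ can be partitioned into fans, each spanning a space of dimension at most $3$.

*Proof.* The subgroup $H=\mathbb F_{Q^2}^\times\mathbb F_{Q^3}^\times$ has index $Q^2-Q+1$. Choose $\omega\in\mathbb F_{Q^2}\setminus\mathbb F_Q$ and $\xi\in\mathbb F_{Q^3}\setminus\mathbb F_Q$. Then $\{1,\omega\}$ is a basis of $\mathbb F_{Q^6}$ over $\mathbb F_{Q^3}$. We claim that the $Q^2-Q+1$ elements
$$1\quad\text{and}\quad \omega+\eta\qquad(\eta=a\xi+b,\ \ a\in\mathbb F_Q^\times,\ b\in\mathbb F_Q)$$
lie in distinct cosets of $H$.

Let $\gamma\in\mathbb F_{Q^2}^\times$ and $\delta\in\mathbb F_{Q^3}^\times$. Write $\gamma=g_0+g_1\omega$ and $\gamma\omega=h_0+h_1\omega$ with $g_i,h_i\in\mathbb F_Q$.

If $\omega+\eta=\gamma\delta$, then $\delta g_1=1$ and $\eta=g_0/g_1\in\mathbb F_Q$, which is false.

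Suppose $\omega+\eta'=\gamma\delta(\omega+\eta)$, where $\eta'=a'\xi+b'$ with $a'\ne0$. Comparing coordinates gives $1=\delta(h_1+g_1\eta)$ and $\eta'=\delta(h_0+g_0\eta)$, so
$$\eta'(h_1+g_1\eta)=h_0+g_0\eta .$$
The elements $1,\xi,\xi^2$ are independent over $\mathbb F_Q$, and the coefficient of $\xi^2$ gives $g_1aa'=0$. Thus $\gamma\in\mathbb F_Q$. Comparing coefficients of $\omega$ now gives $\gamma\delta=1$, so $\eta=\eta'$. This proves the claim.

The listed elements represent the projective points of the fan
$$C=\bigcup_{a\ne0}\langle1,\omega+a\xi\rangle\setminus\{0\}\subseteq\langle1,\omega,\xi\rangle .$$
Hence the fans $hC$, for $h\in H/\mathbb F_Q^\times$, partition $\mathbb F_{Q^6}^\times$. ∎

Start from Lemma 4 and apply Lemma 2 with $F=\mathbb F_{Q^6}$ a total of $d$ times. This partitions the nonzero vectors of $\mathbb F_Q^{6d+5}$ into one $(Q^2,Q)$-tile and some $(Q^2,Q-1)$-tiles. Lemma 1 now gives Theorem A. ∎

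## 4. Tiles of every type in characteristics 2 and 3

In Sections 4–6, fix $p\in\{2,3\}$ and $q=p^e=\alpha+\beta$ as in Theorem B. Thus $p\nmid\alpha\beta$, $2\le\beta\le q-2$ and $q\ge8$.

A *point* is a 1-dimensional $\mathbb F_p$-subspace. For a set $A$ closed under multiplication by $\mathbb F_p^\times$, let $[A]$ be the indicator function of the set of points spanned by its nonzero vectors.

Put
$$U=\mathbb F_q\oplus(\mathbb F_q/\mathbb F_p),\qquad t=\dim U=2e-1,$$
and for $a\in\mathbb F_q$ put
$$U_a=\{(x,\,ax+\mathbb F_p):x\in\mathbb F_q\}.$$
For $a\ne b$, the intersection $P_{a,b}=U_a\cap U_b$ is defined by $(a-b)x\in\mathbb F_p$. So it is a point, spanned by a vector with first coordinate $1/(a-b)$.

For $S\subseteq\mathbb F_q$, let $C_S$ be the set of nonzero vectors lying in at least one, but fewer than $p$, of the spaces $U_a$ with $a\in S$. We claim that **$C_S$ is a $(q,|S|)$-tile.**

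To see this, fix an additive character $\psi$ of $\mathbb F_q$ that is nontrivial on $\mathbb F_p$. Define a character of $U_a$ by $\chi_a(x,ax+\mathbb F_p)=\psi(ax)$. At a nonzero vector of $P_{a,b}$ we have $\chi_a/\chi_b=\psi((a-b)x)\ne1$. So the sets $\{\chi\in\widehat U:\chi|_{U_a}=\chi_a\}$ are pairwise disjoint. Let $B$ be their union over $a\in S$.

By (F2), $\widehat B(0)=|S|/q$. If $u\ne0$ lies in exactly $m$ of the $U_a$ with $a\in S$, then $q\widehat B(u)$ is a sum of $m$ distinct $p$-th roots of unity. In particular $m\le p$. Because $p\le3$, this sum has modulus $1$ for $0<m<p$, and it is $0$ for $m\in\{0,p\}$. This proves the claim.

Put $\kappa=2/(p-1)$. The expression $m-\kappa\binom m2$ is also $1$ for $0<m<p$ and $0$ for $m\in\{0,p\}$. Therefore
$$[C_S]=\sum_{a\in S}[U_a]-\kappa\sum_{\{a,b\}\subseteq S}[P_{a,b}]. \tag{3}$$

A *standard tile* is the image of some $C_S$ with $|S|=\beta$ under an injective linear map defined on $U$. It has $c=\alpha\beta/(p-1)$ points, and $p\nmid c$. The graph of a linear map over a standard tile is again standard. A set is *tileable* if it is a disjoint union of standard tiles.

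A linear combination of tiles will mean a combination of their indicators $[C]$. Let $\mathbb Z_{(p)}$ be the ring of rationals with denominator prime to $p$.

**Lemma 6.** Let $Z$ be an $\mathbb F_p$-space with $\dim Z\ge t+1$.

1. For any points $x,y$ of $Z$, the function $[x]-[y]$ is a $\mathbb Z[1/p]$-combination of standard tiles in $Z$.
2. The function $[Z]$ is a $\mathbb Z_{(p)}$-combination of standard tiles in $Z$. So is $[\phi(C_{S'})]$, for every $S'\subseteq\mathbb F_q$ and every injective linear map $\phi:U\to Z$.

*Proof.* (1) Take $|S|=\beta$ and a basis $u_1,\dots,u_t$ of $U$ with $u_1\in C_S$. Assume $x\ne y$. Choose independent vectors $x_0,y_0,w_2,\dots,w_t$ in $Z$ with $x=\langle x_0\rangle$ and $y=\langle y_0\rangle$. Define $\phi,\phi':U\to Z$ by $\phi(u_1)=x_0$, $\phi'(u_1)=y_0$, and $\phi(u_i)=\phi'(u_i)=w_i$ for $i\ge2$.

Let $G$ be the group of linear maps of $\langle x_0,y_0,w_2,\dots,w_t\rangle$ that fix $x_0,y_0$ and add to each $w_i$ an arbitrary multiple of $x_0-y_0$. It has order $p^{t-1}$. For $u\notin\langle u_1\rangle$, the vectors $\phi(u)$ and $\phi'(u)$ lie in the same $G$-orbit. Hence
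$$\sum_{g\in G}\bigl([g\phi(C_S)]-[g\phi'(C_S)]\bigr)=p^{t-1}([x]-[y]).$$

(2) Let $L$ be the $\mathbb Z_{(p)}$-span of the standard tiles in $Z$. It is invariant under $GL(Z)$. Identify $U$ with $\phi(U)$.

Let $0,1,a,b$ be distinct elements of $\mathbb F_q$. Choose a set $S_0$ of $\beta-2$ other elements, which is possible since $2\le\beta\le q-2$. Add (3) for $S_0\cup\{0,b\}$ and $S_0\cup\{1,a\}$, and subtract it for $S_0\cup\{0,a\}$ and $S_0\cup\{1,b\}$. This gives
$$\kappa\bigl([P_{0,a}]+[P_{1,b}]-[P_{0,b}]-[P_{1,a}]\bigr)\in L. \tag{4}$$
We deduce that $\kappa([x]-[y])\in L$ for some distinct points $x,y$.

*Case $p=3$.* Take $a=2$ and $b\notin\mathbb F_3$. Then $P_{0,a}=P_{1,a}=\langle(1,0)\rangle$. Also $P_{0,b}\ne P_{1,b}$, because $b$ and $b-1$ are independent over $\mathbb F_3$. So (4) has the required form.

*Case $p=2$.* Take $a\notin\{0,1\}$ and $b\notin\{0,1,a,a+1\}$. The vectors spanning the four points have distinct nonzero first coordinates, whose sum is
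$$\frac1{a^2+a}+\frac1{b^2+b}\ne0 .$$
So every linear relation among the four vectors involves exactly three of them. There is at most one such relation, since two would add up to a relation involving two vectors. Hence one of the vectors lies outside the span of the other three. Apply to (4) an element of $GL(Z)$ that moves this vector and fixes the other three, and subtract.

The group $GL(Z)$ is 2-transitive on points, so $\kappa([x]-[y])\in L$ for all points $x,y$. Summing over the points $y$ of a standard tile gives $\kappa c[x]\in L$. Since $c$ is a unit, $\kappa[x]\in L$ for every point $x$.

Now (3) gives $\sum_{a\in S}[U_a]\in L$ whenever $|S|=\beta$. Exchanging one element of $S$ shows that all the $[U_a]$ are congruent modulo $L$. Thus $\beta[U_a]\in L$, and so $[U_a]\in L$. By (3), $[C_{S'}]\in L$ for every $S'$.

By invariance, $L$ contains the indicator of every $e$-dimensional subspace of $Z$. The sum of all these is $[Z]$ times the number of such subspaces through a point. That number is a Gaussian binomial coefficient, hence $\equiv1\pmod p$. So $[Z]\in L$. ∎

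## 5. From linear combinations to tilings

We use Weil's bound [8, Theorem 5.41] in the following form. Let $\eta$ be a multiplicative character of order $R>1$ of a finite field $F$. If a monic $f\in F[z]$ is not an $R$-th power and has $m$ distinct roots in its splitting field, then
$$\Bigl|\sum_{z\in F}\eta(f(z))\Bigr|\le(m-1)\sqrt{|F|}.$$

**Lemma 7.** Fix an $\mathbb F_p$-space $V$ and an integer $R\ge1$. Let $F=\mathbb F_{p^N}$, where $R(p-1)\mid p^N-1$ and $N$ is sufficiently large. Let $H\supseteq\mathbb F_p^\times$ be the subgroup of index $R$ in $F^\times$. For any assignment of cosets of $H$ to the points of $V$, there is a linear map $\phi:V\to F$ sending each nonzero vector into the coset assigned to its point. In particular, $\phi$ is injective.

*Proof.* Use induction on $\dim V$. Write $V=V'\oplus\langle u\rangle$, with $\phi$ already defined on $V'$. The new points are $\langle u+x\rangle$ for $x\in V'$. So we need $z=\phi(u)$ such that $z+\phi(x)$ lies in a prescribed coset $g_xH$ for each $x\in V'$. The $m=|V'|$ elements $\phi(x)$ are distinct.

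Let $\eta$ be a character of order $R$. On $F^\times$, the indicator of $gH$ is $y\mapsto R^{-1}\sum_{i=0}^{R-1}\eta(y/g)^i$. Multiply these indicators and sum over the $z$ for which no $z+\phi(x)$ is zero. By Weil's bound, the number of suitable $z$ is $|F|/R^m+O_m(\sqrt{|F|})$. This is positive for large $N$. ∎

Apply Lemma 7 with $V=U$ and $R=c$, assigning distinct cosets to the $c$ points of a tile $C_S$ with $|S|=\beta$. The sets $h\phi(C_S)$, for $h\in H/\mathbb F_p^\times$, then partition $F^\times$.

Let $T$ be the order of $p$ modulo $\alpha\beta$. Together with Lemma 2, we have proved:

**(E)** If $N$ is a sufficiently large multiple of $T$ and $F=\mathbb F_{p^N}$, then $F^\times$ is tileable. So is $(W\oplus F)\setminus W$, for every space $W$ with $\dim W\ge t$.

**Lemma 8.** Let $X,Y\subseteq V^\times$, and let $F=\mathbb F_{p^N}$ with $N$ sufficiently large. In the sums below, tiles may be repeated.

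1. Suppose $R[Y]$ is a sum of standard tiles and $R(p-1)\mid p^N-1$. Then $Y\times F^\times$ is tileable.
2. Suppose $M[X]$ is a sum of standard tiles, where $M>1$ is a power of $p$ and $\mathbb F_M\subseteq F$. Then $X\times F$ is tileable.

*Proof.* In each case, let $C_1,C_2,\dots$ be the tiles in the sum.

(1) Let $H$ have index $R$ in $F^\times$. At each point of $Y$, label the $R$ tiles through it bijectively by the cosets of $H$. By Lemma 7, there are linear maps $\phi_i:V\to F$ that send each $x\in C_i$ into the label of $C_i$ at $\langle x\rangle$.

For $(x,y)\in Y\times F^\times$, there is exactly one pair $(i,h)$ with $x\in C_i$, $h\in H$ and $y=h\phi_i(x)$. So the graphs of the maps $h\phi_i$ over $C_i$ partition $Y\times F^\times$.

(2) Identify $V$ with $\mathbb F_p^d$, and let $\mathcal R$ contain one spanning vector of each point. For each nonzero $(a_x)\in\mathbb F_M^{\mathcal R}$, consider the polynomial
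$$\sum_{x\in\mathcal R}a_x\prod_{y\in\mathcal R\setminus\{x\}}(y\cdot\tau)$$
in the variables $\tau=(\tau_1,\dots,\tau_d)$. It is nonzero, because it is not divisible by $x\cdot\tau$ when $a_x\ne0$.

For large $F$, choose $\tau\in F^d$ at which none of these finitely many polynomials, and none of the forms $x\cdot\tau$, vanishes. Put $\phi(x)=x\cdot\tau$. Then the elements $1/\phi(x)$, for $x\in\mathcal R$, are linearly independent over $\mathbb F_M$.

Let $\operatorname{Tr}:F\to\mathbb F_M$ be the trace. Choose $z_x\in F$ with $\operatorname{Tr}(z_x/\phi(y))=\delta_{xy}$ for $x,y\in\mathcal R$. Also choose linear maps $\mu_x:V\to\mathbb F_p$ with $\mu_x(x)=1$.

At each point $\langle x\rangle$ of $X$, label the $M$ tiles $C_i$ through it bijectively by elements $b_i(x)\in\mathbb F_M$. Define linear maps $\psi_i:V\to F$ by
$$\psi_i(y)=\sum_{x\in\mathcal R\cap C_i}b_i(x)\,z_x\,\mu_x(y).$$
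Then $\operatorname{Tr}(\psi_i(x)/\phi(x))=b_i(x)$ for all $x\in C_i$.

Consider the graphs of $\psi_i+h\phi$ over $C_i$, for all $i$ and all $h\in\ker\operatorname{Tr}$. A pair $(x,y)\in X\times F$ lies in a graph with index $i$ exactly when $x\in C_i$ and $\operatorname{Tr}(y/\phi(x))=b_i(x)$. This holds for exactly one $i$, and then $h=(y-\psi_i(x))/\phi(x)$ is determined. ∎

The next lemma removes negative coefficients.

**Lemma 9.** Let $V=W\oplus F$ with $\dim F\ge t$ and $|F|>c$. Let $A\subseteq W^\times$ be closed under $\mathbb F_p^\times$, and put $X=A\cup(V\setminus W)$. Let $\Lambda$ be $\mathbb Z[1/p]$ or $\mathbb Z_{(p)}$. Suppose $[X]$ is a $\Lambda$-combination of standard tiles contained in $X$. Then $m[X]$ is a sum of standard tiles, for some positive integer $m$ that is a unit of $\Lambda$.

*Proof.* We first give strictly positive real weights to all standard tiles in $X$, so that each point of $X$ has load $1$. Here the *load* of a point is the total weight of the tiles through it. Let $\Gamma\le GL(V)$ be the pointwise stabilizer of $W$. It is transitive on $V\setminus W$.

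Begin by giving every standard tile in $X$ a small weight $\varepsilon>0$.

For each point $x$ of $A$, there is a standard tile in $x\oplus F$ whose only point in $W$ is $x$. Add weight uniformly over its $\Gamma$-orbit until $x$ has load $1$. After this, the points outside $W$ have a common load, which is at most
$$O(\varepsilon)+\frac{(c-1)|A|}{|V\setminus W|}\le O(\varepsilon)+\frac{c-1}{c}<1 .$$
Raise this load to $1$ by adding weight uniformly over the $\Gamma$-orbit of a standard tile in $F$.

So the linear system $\sum_C w_C[C]=[X]$ has a strictly positive real solution. By hypothesis it also has a solution over $\Lambda$. Its real kernel has a basis of integer vectors, and $\Lambda$ is dense in $\mathbb R$. Hence the solutions over $\Lambda$ are dense among the real solutions. Choose a positive one and clear denominators. ∎

## 6. Proof of Theorem B

The numbers $\alpha,\beta,p$ are pairwise coprime. So $\lambda$ and $v$ are both integers exactly when (2) holds, and this proves necessity.

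Suppose (2) holds for some power of $p$. Then it holds for $s=p^j$ exactly when $j$ lies in one residue class modulo $T$.

Choose $s_1$ satisfying (2) and a space $V_1\supseteq U$ with $|V_1|=qs_1$ and $\dim V_1\ge t+1$. Fix $C'=C_{S'}\subseteq U$ with $|S'|=\beta+1$, and put $A=V_1^\times\setminus C'$. Then
$$|A|=\alpha(s_1-1)+\beta(s_1+1)-\alpha\beta,$$
which is divisible by $\alpha\beta$. So the number of points of $A$ is a multiple of $c$.

Choose fields $F_1,F_2$ as in (E), each of dimension at least $\dim V_1$. Put
$$V_2=V_1\oplus F_1,\qquad V_3=V_2\oplus F_2,$$
$$Y=C'\cup(V_2\setminus V_1),\qquad X=A\cup(V_3\setminus V_2).$$
Then $V_3^\times=X\sqcup Y$. By (E), the sets $V_2\setminus V_1$ and $V_3\setminus V_2$ are tileable.

**Step 1: $M[X]$ is a sum of standard tiles for some power $M>1$ of $p$.**

Let $L_X$ be the $\mathbb Z[1/p]$-span of the standard tiles contained in $X$. Fix a point $y$ of $F_2$. For each point $x$ of $A$, we have $(x\oplus F_2)^\times\subseteq X$. So Lemma 6(1) gives $[x]\equiv[y]\pmod{L_X}$. The same congruence holds for each point $x$ of $F_2$.

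Summing over a standard tile in $F_2$ gives $c[y]\in L_X$. The number of points of $A$ is a multiple of $c$, so $[A]\in L_X$. Since $V_3\setminus V_2$ is tileable, $[X]\in L_X$. Apply Lemma 9 with $W=V_2$, and multiply by $p$ if necessary.

**Step 2: $R[Y]$ is a sum of standard tiles for some $R$ prime to $p$.**

Let $L_Y$ be the $\mathbb Z_{(p)}$-span of the standard tiles contained in $Y$. Fix an injective linear map $\iota:V_1\to F_1$. For $z\in F_1$, put $C'_z=\{(x,z\iota(x)):x\in C'\}$. These sets partition $C'\times F_1$, and $C'_0=C'$. Hence
$$[C']=\sum_{\text{points }x\text{ of }C'}\bigl([x\oplus F_1]-[F_1]\bigr)-\sum_{z\ne0}[C'_z]. \tag{5}$$

The spaces $F_1$ and $x\oplus F_1$ in (5) have all their nonzero vectors in $Y$. For $z\ne0$, so does the graph of $z\iota$ over $V_1$, which is a space containing $C'_z$. All these spaces have dimension at least $t+1$.

By Lemma 6(2), every term on the right of (5) lies in $L_Y$. Since $V_2\setminus V_1$ is tileable, $[Y]\in L_Y$. Apply Lemma 9 with $W=V_1$.

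**Step 3: one exact tiling.**

Take $F=\mathbb F_{p^N}$, where $N$ is large and divisible by $T$, by $\log_pM$, and by the order of $p$ modulo $R(p-1)$. Put $V_4=V_3\oplus F$. Then
$$V_4^\times\setminus C'=(X\times F)\ \sqcup\ (Y\times F^\times)\ \sqcup\ \bigl((V_2\setminus V_1)\times\{0\}\bigr)\ \sqcup\ (\{0\}\times F^\times).$$
The first two parts are tileable by Lemma 8, and the last two by (E). Moreover $|V_4|=qs_0$ with $s_0$ satisfying (2), because every dimension added to $V_1$ was a multiple of $T$.

**Step 4: all large $s$.**

Every sufficiently large $s$ satisfying (2) equals $s_0p^{N'}$, where $N'$ is a large multiple of $T$. Put $V=V_4\oplus\mathbb F_{p^{N'}}$. By (E), the set $V\setminus V_4$ is tileable. So $V^\times$ is partitioned into the $(q,\beta+1)$-tile $C'$ and some $(q,\beta)$-tiles. Lemma 1 completes the proof. ∎

## 7. Proof of Theorem C

Fix $0<\theta_1<\theta_2<1$. We find coprime $\alpha,\beta\ge2$ with $\alpha+\beta=3^e$ and $\theta_1<\alpha/3^e<\theta_2$, such that some power of $3$ satisfies (2). Arbitrarily large powers of $3$ then satisfy (2). By Theorem B and (1), the number $\beta/3^e=1-\alpha/3^e$ is a limit of densities, which proves the theorem.

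**Choice of $e$.** Let $M=2^u$ be large. Start with the least odd $e\ge M^{1/3}$. Increase $e$ by $2$ until the least positive residue of $3^e$ modulo $M$ is at least $M/9$. Each step multiplies that residue by $9$, so at most $u$ steps are needed.

Put $x=3^e$. Then $\log x\asymp M^{1/3}$. The least positive residue $m_0$ of $x-1$ modulo $M$ is at least $M/10$.

**Candidates for $\alpha$.** The Siegel–Walfisz theorem [3, Chapter 22] implies that, for fixed $A$, the number of primes in $(\theta_1x,\theta_2x)$ in a reduced class modulo $m\le(\log x)^A$ is
$$(1+o(1))\frac{(\theta_2-\theta_1)x}{\varphi(m)\log x},$$
uniformly in $m$ and the class. Take $m=3M$. We obtain $\gg xM^{-4/3}$ primes $\alpha\in(\theta_1x,\theta_2x)$ with
$$\alpha\equiv1\pmod M,\qquad\alpha\equiv2\pmod3 .$$

**Removing bad candidates.** Call $\alpha$ *bad* if $\beta=x-\alpha$ has a prime factor $\ell\equiv1\pmod M$. In that case $\beta=\ell m$ with $m\equiv m_0\pmod M$.

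For a given $m$, there are at most $x/(mM)$ integers $\ell\equiv1\pmod M$ with $1<\ell\le x/m$. So the number of bad $\alpha$ is at most
$$\frac xM\sum_{\substack{1\le m\le x\\ m\equiv m_0\ (\mathrm{mod}\ M)}}\frac1m\ \le\ \frac xM\Bigl(\frac{10}M+\frac{1+\log x}{M}\Bigr)\ \ll\ xM^{-5/3}.$$
For large $M$, some candidate $\alpha$ is therefore not bad. Fix it. Since $3\nmid\alpha$, the numbers $\alpha$ and $\beta$ are coprime, and $3\nmid\beta$.

**Checking (2).** Quadratic reciprocity gives $\left(\frac3\alpha\right)=\left(\frac\alpha3\right)=-1$. Hence $3^{(\alpha-1)/2}\equiv-1\pmod\alpha$.

Since $e$ is odd, $\beta\equiv2\pmod4$. No prime factor of $\beta$ is $\equiv1\pmod M$. So the order of $3$ modulo $\beta$ is $2^iw$, where $w$ is odd and $2^i$ divides $M/2$. Also $M/2$ divides $(\alpha-1)/2$.

Thus $s=3^{w(\alpha-1)/2}$ satisfies $s\equiv-1\pmod\alpha$ and $s\equiv1\pmod\beta$. ∎

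## 8. Novelty of the parameters, and consequences

In Theorems A and B, the order $n$ is a power of a prime dividing $v$. This excludes every family with $\gcd(v,n)=1$. It also excludes the counterexamples to the multiplier conjecture in [15, 16]. It remains to compare with the table in Section 1.

**Theorem A with $Q\ge3$.** Here $r\ge17$, so (1) gives $k/v\le\frac29+\frac1{153}<\frac14$. By (1), the only family in the table that can have such a density, allowing complements, is McFarland's.

In that case $\lambda=s(s-1)/(Q_0-1)$ for some prime power $Q_0$. Equality with our $\lambda$ would give
$$(Q_0-1)\,\beta\,\frac{s+1}\alpha=s-1 .$$
Then $(s+1)/\alpha$ would divide both $s+1$ and $s-1$. This is impossible, since $(s+1)/\alpha\ge Q+1>2$.

**Theorem B with $|\alpha-\beta|\ge3$.** The fractions $\alpha/q$ and $\beta/q$ are in lowest terms, and neither has numerator $1$. If $\beta/q=\frac12\pm\frac1{2m}$, then $\alpha-\beta$ divides $q$. It then divides $\gcd(2\alpha,2\beta)=2$, a contradiction. So $\beta/q\notin\mathcal L$. By (1), the parameters lie outside the five families for all large $s$.

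**Designs and frames.** Each difference set above gives a symmetric $2$-$(v,k,\lambda)$ design. It also gives a harmonic equiangular tight frame of $v$ vectors in $\mathbb C^k$ (see [5, Section 2.2]). By Theorem C, the redundancies $v/k$ of complex equiangular tight frames are dense in $[1,\infty)$.

**Strongly regular graphs.** In characteristic $2$, translate the blocks $B_g$ in Lemma 1 so that none contains the identity, or so that all do. They remain blocks for the same tiles. The symmetric matrix $\bigl(1_D(g+h)\bigr)_{g,h}$ then has constant diagonal, and its square is $nI+\lambda J$. This gives strongly regular graphs with parameters $(v,k,\lambda,\lambda)$ and $(v,k-1,\lambda-2,\lambda)$. One example is $(26624,5056,960,960)$.

**Limitations.** The proof of Theorem B gives no useful estimate for the threshold on $s$. Its tiles also require $p\le3$. For $p\ge5$ we obtain only the pairs $(\alpha,\beta)$ of Theorem A.
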